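# A non-trivial and sharp phase transition for random interlacements on every transient quasi-transitive graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every transient quasi-transitive graph the critical level for percolation of the vacant set of random interlacements satisfies $0<u_*<\infty$. For every $u>u_*$ the volume of a vacant cluster has a stretched exponential tail. For $u<u_*$ the percolation probability is bounded below by a power of $u_*-u$. We also prove that the Gaussian free field percolates above a strictly positive level on every uniformly transient graph of bounded degree.

## 1. Introduction

Let $\mathcal G=(V,E)$ be a connected transient graph with unit conductances and degrees at most $\Delta$. The interlacement set $\mathcal I^u$ at level $u\ge0$ [Sz1, Te] is characterised by
$$\mathbb P(\mathcal I^u\cap A=\emptyset)=e^{-u\,\mathrm{cap}(A)}\qquad\text{for finite }A\subset V .$$
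Let $\mathcal C^u_x$ be the cluster of $x$ in the vacant set $\mathcal V^u=V\setminus \mathcal I^u$. Put
$$\theta_n(u)=\sup_x\mathbb P(|\mathcal C_x^u|\ge n)\quad(1\le n\le\infty),\qquad u_*=\inf\{u:\theta_\infty(u)=0\}.$$

By Collin's 0–1 law for monotone non-local events [Co], the probability that $\mathcal V^u$ has an infinite cluster is always $0$ or $1$. Two basic questions remain. The first, raised by Teixeira [Te], is whether both values occur, that is, whether $0<u_*<\infty$. The second is whether the transition is sharp.

### Previous results

*Non-triviality.* On $\mathbb Z^d$, $d\ge3$, it is due to Sznitman [Sz1] and Sidoravicius–Sznitman [SS]. Teixeira [Te] proved $u_*<\infty$ on nonamenable graphs and $u_*>0$ on products $\mathcal G\times\mathbb Z$ when $\mathcal G$ satisfies a six-dimensional isoperimetric inequality. He also solved the model on trees. Sznitman [Sz2] treated further products. On nonamenable Cayley graphs, $u_*>0$ follows from [BLPS].

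Drewitz, Prévost and Rodriguez [DPR1, DPR2] proved $0<u_*<\infty$, and positivity of the critical level $h_*$ of the free field, on a class of graphs with regular polynomial volume growth and Green function decay. This class contains the transient Cayley graphs of polynomial growth. Supercritical percolation clusters of $\mathbb Z^d$ are treated in [CLN]. These results do not cover general amenable groups of superpolynomial growth.

*Sharpness.* On $\mathbb Z^d$ it was proved by Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira in a series of three papers [DGRST]. To my knowledge it was not known on any other graph, apart from the exactly solvable case of trees.

### New results

**Theorem 1.** *There are universal constants $\gamma>0$ and $b<\infty$ such that the following holds on every transient quasi-transitive graph. We have $0<u_*<\infty$, and*

1. *for every $u>u_*$ there is $C(u)<\infty$ with $\theta_n(u)\le C(u)e^{-n^\gamma}$ for all $n\geq1$;*
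2. *there is $c>0$ with $\theta_\infty(u)\ge c\,(u_*-u)^b$ for all $u<u_*$.*

No assumption is made on growth, amenability or unimodularity. On $\mathbb Z^d$, part 1 gives a new proof of the subcritical half of [DGRST], and part 2 appears to be new. We do not address supercritical local uniqueness, which [DGRST] also establishes on $\mathbb Z^d$. Our exponents are far from optimal.

Theorem 1 follows from two results that need no symmetry. Let $P_x$ be the law of the continuous-time walk that crosses each edge at rate $1$. Let $p_t$ be its heat kernel and $G=\int_0^\infty p_t\,dt$. The Gaussian free field $\varphi$ is the centred Gaussian field with covariance $G$.

**Theorem 2.** *Suppose $\sup_xG(x,x)\le G_0<\infty$. There are $h,c>0$, depending only on $\Delta$ and $G_0$, such that each vertex lies in an infinite cluster of $\{\varphi>h\}$ with probability at least $c$. The same holds for $\mathcal V^{h^2/2}$. In particular $h_*>0$ and $u_*>0$.*

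**Theorem 3.** *Suppose that*
$$p_t(x,y)\le C_0t^{-3/2}\qquad(x,y\in V,\ t>0).\tag{H}$$
*Let $b=31000$. There is $K_*=K_*(\Delta,C_0)$ such that for all $K\ge K_*$, $u\in[0,K]$ and $m\in[1,\infty)$,*
$$\theta_m(u)\le K^{-b}\quad\Longrightarrow\quad\theta_{mK^b}(u+1/K)\le e^{-K}.$$

**Proof of Theorem 1.** A transient quasi-transitive graph satisfies the three-dimensional isoperimetric inequality, and hence (H). This follows from theorems of Gromov, Trofimov and Varopoulos; see [Wo, §5 and §14]. So Theorem 2 gives $u_*>0$.

Suppose that $K\ge K_*$, $u\le K$ and $\theta_m(u)\le K^{-b}$. Put $K_j=K^{2^j}$. After enlarging $K_*$, we have $e^{-K_j}\le K_{j+1}^{-b}$, $\sum_j1/K_j\le2/K$ and $K_0\cdots K_j\le K_j^2$. Iterating Theorem 3 gives $\theta_{mK_j^{2b}}(u+2/K)\le e^{-K_j}$ for every $j$. Hence
$$\theta_n(u+2/K)\le\exp\big(-(n/m)^{1/(4b)}\big)\qquad(n\ge mK^{2b}).\tag{1}$$

Since $\theta_1(K)\le e^{-cK}$, we may take $u=K$ large and $m=1$. Thus $u_*<\infty$.

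By quasi-transitivity, $\theta_m(u)\downarrow\theta_\infty(u)$. So (1) applies at any level above $u_*$ with $K$ arbitrarily large, which proves part 1 with $\gamma=1/(5b)$.

If $u<u_*$, take $K=\max\{K_*,u_*,3/(u_*-u)\}$. Then (1) must fail for every $m$, so $\theta_\infty(u)\ge K^{-b}$. This is part 2. ∎

The same argument gives $0<u_*<\infty$ on every bounded-degree graph satisfying (H).

### Method

Theorem 2 uses the exploration argument of Bricmont, Lebowitz and Maes [BLM], which gives $h_*\ge0$. We show that the exploration overshoots by a fixed amount. In Lupu's loop representation a connection needs at most two excursions from any given vertex, and this rules out entropic repulsion.

For Theorem 3 we use the OSSS inequality, as in [DRT], with a ghost field as in [Hu]. Muirhead [Mu] used OSSS for strongly correlated Gaussian fields. For interlacements the obstacle is that the independent objects are infinite trajectories, so they do not have small revealment. We remove it in two steps.

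- Section 4 proves an analogue of Friedgut's junta theorem [Fr]. A monotone event without a sharp threshold essentially depends on a set $J$ of controlled size. The proof exchanges the futures of two crossing trajectories.
- Section 5 replaces the trajectories near $J$ by independent pieces of size polylogarithmic in $|J|$. Comparison with finite-length walks is an idea from [DGRST], and interpolation compensated by sprinkling goes back to [DGRSY]. Since our comparison is needed only near $J$, additive errors are acceptable and no surgery on pivotal configurations is required.

## 2. Proof of Theorem 2

Fix a vertex $o$, a finite connected set $\Lambda\ni o$, and $h>0$. Let $\varphi^\Lambda$ be the free field that vanishes outside $\Lambda$. Its covariance satisfies $1/\Delta\le G_\Lambda(x,x)\le G_0$ for $x\in\Lambda$. Put $\psi=\varphi^\Lambda-h$ and $\mathsf P=\{x\in\Lambda:\psi_x>0\}$.

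We use two standard facts about the cable graph of $\Lambda$; see [LJ], [Lu] and [ALS, §2].

**(L1)** Take a loop soup of intensity $1/2$ and an independent Poisson process of boundary-to-boundary excursions of intensity $h^2/2$. Two trajectories belong to the same cluster if a finite chain of intersecting trajectories joins them. Give the sign $-$ to clusters that contain a boundary excursion, and independent fair signs to the others. The sign times the square root of twice the total local time has the law of $\psi$.

**(L2)** The total local time $\ell$ of the loops at a vertex $x$ has the law of $(\varphi_x^\Lambda)^2/2$. Given $\ell$, the excursions from $x$ made by these loops form a Poisson process whose intensity is $\ell$ times a fixed measure. The loops through $x$ are independent of all other trajectories.

**Lemma 4.** *There is $M=M(\Delta,G_0)$ with the following property. Let $F_1$ be a decreasing event for $\mathsf P$. Let $F_2$ be either the sure event or the event that $\mathsf P$ contains a path between two given sets. Then $F=F_1\cap F_2$ satisfies*
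$$\mathbb P(F,\ \psi_x>M)\le\mathbb P(F)/(2\Delta)\qquad\text{for all }x\in\Lambda.$$

*Proof.* Split the loops through $x$ into excursions from $x$. This does not change which vertices lie in the same cluster. Let $q(t)=\mathbb P(F,\psi_x>0\mid\ell=t)$. We claim that
$$q(s)\ge(s/t)^2q(t)\qquad(0<s<t).$$

Pass from $\ell=t$ to $\ell=s$ by keeping each excursion from $x$ independently with probability $s/t$. Only the cluster $\mathcal K$ of $x$ changes. The fragment containing $x$ inherits the coin of $\mathcal K$, and the other fragments receive new coins.

Suppose that $F\cap\{\psi_x>0\}$ holds before thinning. Then $\mathcal K$ is positive and contains no boundary excursion. So $\mathsf P$ can only shrink, $F_1$ persists, and $x$ stays positive.

Take a path witnessing $F_2$. If it avoids $\mathcal K$, it persists. Otherwise let $z,z'$ be its first and last vertices in $\mathcal K$. A shortest chain from $z$ to $x$ uses at most one excursion from $x$, and the same holds for $z'$. These excursions are kept with probability at least $(s/t)^2$. In that case $z$ and $z'$ lie in the new cluster of $x$, whose vertex set is connected and positive. Thus $F_2$ persists, which proves the claim.

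On $\{\psi_x>0\}$ we have $\psi_x^2=2\ell$. So for $M\ge2$,
$$\mathbb P(F,\psi_x>M)\le\mathbb E[\ell^2;\ell>M^2/2]\,\inf_{[1,2]}q\le\frac{\mathbb E[\ell^2;\ell>M^2/2]}{\mathbb P(1\le\ell\le2)}\,\mathbb P(F).$$
By (L2), the ratio tends to $0$ as $M\to\infty$, uniformly in $x$, $\Lambda$ and $h$. ∎

Let $X$ be the union of the clusters of $\mathsf P$ that are adjacent to $\Lambda^c$. Let $S\supset X$ be the set of vertices of $\Lambda$ with a neighbour in $X\cup\Lambda^c$. The event $\{S=S_0\}$ is determined by $\psi|_{S_0}$. Let $Y$ be an independent discrete-time walk from $o$, and let $\tau$ be its hitting time of $S$. The Markov property of the field gives
$$-h=\mathbb E\psi_o=\mathbb E\psi_{Y_\tau}.$$
If $o\in X$ then $\tau=0$. If $o\notin X$ then $\psi_{Y_\tau}<0$ almost surely.

Fix a path $y_0=o,\dots,y_k=y$ in $\Lambda$, and consider the event
$$F=\{y_0,\dots,y_{k-1}\notin S,\ \psi_y<0\}\cap\{y\in S\}.$$
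Lemma 4 applies to $F$. So, given $F$, with probability at least $1/2$ all neighbours of $y$ have $\psi\le M$.

The event $F$ depends only on signs. Hence, given $F$ and $(\psi_z)_{z\ne y}$, the variable $\psi_y$ is a Gaussian conditioned to be negative. Before conditioning, its variance is $1/\deg y$ and its mean is the average of the neighbouring values. Therefore $\mathbb E[\psi_y;F]\le-c_1\mathbb P(F)$, where $c_1=c_1(\Delta,G_0)>0$. Summing over paths, weighted by their probability under the walk,
$$-h\le\mathbb E[\psi_o;o\in X]-c_1\mathbb P(o\notin X)\le\sqrt{G_0\,\mathbb P(o\in X)}-c_1\mathbb P(o\notin X).$$
With $h=c_1/2$ we obtain $\mathbb P(o\in X)\ge c(\Delta,G_0)>0$.

The set $X$ lies in $\{\varphi^\Lambda>h\}$, and no boundary excursion visits it. Now let $\Lambda\uparrow V$. Then $\varphi^\Lambda$ converges locally in law to $\varphi$. A finite set $A$ is avoided by the boundary excursions with probability $\exp(-\frac{h^2}2\mathrm{cap}_\Lambda(A))$, where the capacity relative to $\Lambda^c$ satisfies $\mathrm{cap}_\Lambda(A)\to\mathrm{cap}(A)$. So the unvisited set converges locally in law to $\mathcal V^{h^2/2}$. In both limits, $o$ is connected to any given distance with probability at least $c$. ∎

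## 3. Preliminaries for Theorem 3

From now on we assume (H). Constants $c,C$, and the meaning of "large" and "small", depend only on $\Delta$ and $C_0$. A path used as a set stands for its range.

### Potential theory

Splitting the time integral gives $\|G\varrho\|_\infty\le t\|\varrho\|_\infty+Ct^{-1/2}\|\varrho\|_1$ for every $t>0$. Hence
$$\|G\varrho\|_\infty\le C\|\varrho\|_\infty^{1/3}\|\varrho\|_1^{2/3}.\tag{2}$$
For finite $A$, write $A[\alpha]=\{x:P_x(\text{hit }A)\ge\alpha\}$. Then
$$\mathrm{cap}(A)\ge c_0|A|^{1/3},\qquad|A[\alpha]|\le C(|A|/\alpha)^3.\tag{3}$$
Indeed, the hitting probability is $Ge_A$, where $e_A\le\Delta1_A$ is the equilibrium measure. So $|A|=\langle G1_A,e_A\rangle\le C|A|^{2/3}\mathrm{cap}(A)$. Likewise, $\alpha|B|\le\langle G1_B,e_A\rangle\le C|B|^{2/3}|A|$ for finite $B\subset A[\alpha]$.

Let $\nu$ be the interlacement intensity on doubly infinite trajectories modulo time shift. The trajectories that hit a finite set $A$ have mass $\mathrm{cap}(A)$. After entering $A$ they evolve as random walks, independently of their past.

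Write $w_t^-$ and $w_t^+$ for the reversed past and the future of $w$ at time $t$. Let $\ell(w)$ be its field of local times. We use the standard rooting identity
$$\int\nu(dw)\int dt\,\Psi(w_t^-,w_t^+)=\sum_x(P_x\otimes P_x)(\Psi).\tag{4}$$
With the Markov property it gives, for $\varrho\ge0$,
$$\nu(\langle\varrho,\ell\rangle^k)\le k!\,\|\varrho\|_1\|G\varrho\|_\infty^{k-1}.\tag{5}$$
Also $\nu(x,y\in w)\le CG(x,y)$, so $\nu(|w\cap A|^2)\le C|A|^{5/3}$.

### Poisson calculus

For a measure $\mu$ on paths or on subsets of $V$, let $\mathcal I(\mu)$ be the union of a Poisson process of intensity $\mu$. Thus $\mathcal I^u=\mathcal I(u\nu)$. All our intensities give finite mass to the sets that meet a given finite set.

A function $\Phi$ of $A\subset V$ is *local* if it depends only on $A\cap\Lambda$ for some finite $\Lambda$. Put $D_B\Phi(A)=\Phi(A\cup B)-\Phi(A)$ and $D^k=D_{w_1}\cdots D_{w_k}$.

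We use the Mecke formula and the following consequences of the chaos expansion [LP, Ch. 4 and 18]. For real local $\Phi$ and $\mathcal I=\mathcal I(\mu)$, set $z_k=\frac1{k!}\int(\mathbb ED^k\Phi(\mathcal I))^2d\mu^{k}$. Then
$$\int\mathbb E(D^j\Phi(\mathcal I))^2d\mu^j=\sum_{k\ge j}\frac{k!}{(k-j)!}\,z_k\qquad(j\ge0).\tag{6}$$
This contains the Poincaré inequality $\operatorname{Var}\Phi(\mathcal I)\le\int\mathbb E(D_w\Phi(\mathcal I))^2d\mu$. It also shows that $g(A)=\mathbb Ef(A\cup\mathcal I^s)$ satisfies
$$\int(D^kg(A))^2d\nu^k\le k!\,s^{-k}\,\mathbb Ef(A\cup\mathcal I^s)^2.\tag{7}$$

For a decreasing local $F$ with values in $[0,1]$, its *influence function* under $\mu$ is $I(A)=-\mathbb ED_AF(\mathcal I(\mu))$. It is increasing in $A$ and takes values in $[0,1]$. Russo's formula reads
$$\tfrac d{dt}\mathbb EF(\mathcal I(\mu_t))=-\dot\mu_t(I),\tag{8}$$
where $I$ is computed under $\mu_t$ and is not differentiated.

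## 4. A junta theorem for interlacements

The first lemma says that a function of the trace cannot depend much on one very unlikely trajectory unless its second differences are large. The reason is that two trajectories can cover the same set in many ways.

**Lemma 5 (switching).** *Let $\Phi$ be local with values in a Hilbert space. Put*
$$\rho(w)=\|D_w\Phi(\emptyset)\|^2,\qquad\rho_2(w,\tilde w)=\|D_wD_{\tilde w}\Phi(\emptyset)\|^2,\qquad\bar\rho(x)=\int_{w\ni x}\rho\,d\nu .$$
*For large $R$,*
$$\int\rho(w)\,\mathbf 1\Big\{\rho(w)>R\sup_{x\in w}\bar\rho(x)\Big\}\,\nu(dw)\le C(\log R)^{-1/12}\big(\nu(\rho)+\nu^2(\rho_2)\big).$$

*Proof.* We use discrete time. Let $N=\lfloor(\log R)^{1/4}\rfloor$. For $\lambda\in2^{\mathbb Z}$ put
$$\mathcal B=\Big\{\lambda\le\rho<2\lambda,\ \rho>R\sup_{x\in w}\bar\rho(x)\Big\},\qquad\mathcal B^+=\{\rho\ge\lambda/100\}.$$
Let $\mathcal B^\circ$ be the set of $w\in\mathcal B$ for which
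$$\nu\{\tilde w:\rho_2(w,\tilde w)\ge\lambda/100\}\le c_0N^{1/3}/2.$$
Each $w\in\mathcal B\setminus\mathcal B^\circ$ satisfies $\rho(w)\le CN^{-1/3}\int\rho_2(w,\cdot)\,d\nu$. Over all $\lambda$, these trajectories contribute at most $CN^{-1/3}\nu^2(\rho_2)$. It remains to bound $\sum_\lambda\lambda\,\nu(\mathcal B^\circ)$.

*Switching times.* Let $m_t(w)$ be the probability that $w(-\infty,t]$, continued by a fresh walk, belongs to $\mathcal B^+$. Suppose $\Phi$ depends only on $\Lambda$. Before $w$ hits $\Lambda$, we have $m_t\le P_{w_t}(\text{hit }\Lambda)$. From the entrance time of any finite set onwards, $m_t$ is a martingale, and it converges to $\mathbf 1_{\mathcal B^+}(w)$.

For $0\le j\le N^2$, let $r_j=\Delta^{-4N(j+1)}$ and $\tau_j=\inf\{t:m_t\ge r_j\}$. This time does not precede the entrance time of the finite set $\Lambda[r_j]$. So the strong Markov property applies, and gives
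$$\nu(\tau_j<\infty)\le\nu(\mathcal B^+)/r_j.\tag{9}$$

For $1\le j\le N^2$ and $1\le i\le N$, let $\tau_{j,i}$ be the first $t\geq\tau_j$ at which $w[\tau_j,t]$ has $i$ distinct vertices. Let $x_{j,i}$ be the position at that time.

The segment $w[\tau_j-1,\tau_{j,i}]$ has at most $N+1$ vertices. Traversing a spanning tree gives a path of length at most $2N$ with the same range and the same endpoints. Since $m_t$ depends only on the range so far and the current position,
$$m_{\tau_{j,i}}\le\Delta^{2N}m_{\tau_j-1}\le\Delta^{-2N}r_{j-1}.\tag{10}$$
The same upper bound holds at all earlier times.

*The switch.* Let $\mathcal D_{j,i}$ be the set of pairs $(w,\tilde w)$ such that $\tau_j(w)<\infty$ and the vertex $x=x_{j,i}(w)$ satisfies $x\in\tilde w$ and $\bar\rho(x)\le2\lambda/R$. Exchange the future of $w$ after $\tau_{j,i}$ with the future of $\tilde w$ after its first visit to $x$. Call the result $(w',w'')$, where $w'$ has the past of $w$. By the strong Markov property, this map is a $\nu^2$-preserving involution of $\mathcal D_{j,i}$.

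Since $w\cup\tilde w=w'\cup w''$, we have, at $\emptyset$,
$$D_w\Phi+D_{\tilde w}\Phi+D_wD_{\tilde w}\Phi=D_{w'}\Phi+D_{w''}\Phi+D_{w'}D_{w''}\Phi.\tag{11}$$

*Counting.* Fix $w\in\mathcal B^\circ$ and $j\ge1$. By (3), the trajectories $\tilde w$ that hit one of the $N$ vertices $x_{j,i}$ have mass at least $c_0N^{1/3}$. We discard three classes of them:

- those with $\rho_2(w,\tilde w)\ge\lambda/100$, which have mass at most $c_0N^{1/3}/2$;
- those in $\mathcal B^+$, which have mass at most $200N/R$ by Markov's inequality;
- those for which $\tau_{j-1}(w')<\infty$ for some $i$, which have mass at most $N\Delta^{1-2N}$ by (10) and the maximal inequality.

Mass at least $1$ remains. For a remaining pair, neither $\tilde w$ nor $w'$ is in $\mathcal B^+$. So (11) forces $w''\in\mathcal B^+$ or $\rho_2(w',w'')\ge\lambda/4$.

Integrate over $w$, sum over $j$ and $i$, and change variables to $(w',w'')$. By (9), the pairs in $\mathcal D_{j,i}$ with $w''\in\mathcal B^+$ have mass at most $200\,\nu(\mathcal B^+)/(Rr_j)$. For the other pairs, $w'$ determines $j$, because $\tau_j(w')<\infty=\tau_{j-1}(w')$. Thus
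$$N^2\nu(\mathcal B^\circ)\le e^{CN^3}R^{-1}\nu(\mathcal B^+)+N\,\nu^2(\rho_2\ge\lambda/4).$$
Multiply by $\lambda$ and sum over $\lambda\in2^{\mathbb Z}$. As $R\ge e^{N^4}$, this gives
$$\sum_\lambda\lambda\,\nu(\mathcal B^\circ)\le CN^{-1}\big(\nu(\rho)+\nu^2(\rho_2)\big).\qquad∎$$

Poisson processes are not hypercontractive. For functions of the interlacement set, the next inequality is a substitute. Its proof starts from the martingale computation behind Wu's modified logarithmic Sobolev inequality [Wu]. Fix a level $v$ and write
$$\mathcal E_k(\psi)=\int\mathbb E(D^k\psi(\mathcal I^v))^2\,d\nu^k.$$

**Lemma 6.** *For every real local $\psi$ and all large $T$,*
$$\mathbb E\psi(\mathcal I^v)^2\le C(1+v)T^{-1/24}\big(\mathcal E_1(\psi)+\mathcal E_2(\psi)\big)+e^{2T}\big(\mathbb E|\psi(\mathcal I^v)|\big)^2.$$

*Proof.* We may assume that $\mathbb E\psi^2=1$ and $\mathbb E|\psi|\le e^{-T}$. Define $\Theta$ by $\Theta(0)=0$ and $\Theta'(z)=\min\{1,T^{-1}\log^+z\}$. Then $\Theta(1)=0$ and $\Theta(z)\ge z-e^{T/2}\sqrt z$. Hence $\mathbb E\Theta(\psi^2)\ge1/2$.

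For $t<v$, condition on $\mathcal I^t$ and consider
$$\Phi(B)=\psi(\mathcal I^t\cup B\cup\tilde{\mathcal I}^{v-t})$$
as an element of $L^2$ of the independent interlacement $\tilde{\mathcal I}^{v-t}$. Put $z=\|\Phi(\emptyset)\|^2$ and $z_w=\|\Phi(w)\|^2$. In the notation of Lemma 5, put $a_1=\nu(\rho)$ and $a_2=\nu^2(\rho_2)$. Then $\mathbb Ea_k=\mathcal E_k(\psi)$ and $|\sqrt{z_w}-\sqrt z|^2\le\rho(w)$.

As a process in $t$, $z$ is a martingale from $1$ to $\psi(\mathcal I^v)^2$. Therefore
$$\frac12\le\int_0^vdt\ \mathbb E\int B(w)\,\nu(dw),\qquad B(w)=\Theta(z_w)-\Theta(z)-\Theta'(z)(z_w-z).\tag{12}$$

Let $R=e^{\sqrt T}$. If $\rho(w)\le R^2z$, then $z_w\le(1+R)^2z$. The bound $\Theta''(y)\le1/(Ty)$ gives
$$B(w)\le T^{-1}\big(z_w\log(z_w/z)-z_w+z\big)\le CT^{-1}(\log R)\,\rho(w).$$
If $\rho(w)>R^2z$, then $B(w)\le|z_w-z|\le3\rho(w)$. So it remains to bound $a_*=\nu(\rho;\,\rho>R^2z)$.

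If $a_1\le Rz$, then Lemma 5 and $\bar\rho\le a_1$ give $a_*\le CT^{-1/24}(a_1+a_2)$.

Suppose instead that $a_1>Rz$. By (6) and Cauchy–Schwarz,
$$a_1^2\le z\Big(a_2+\frac{a_1}{v-t}\Big).$$
So $a_*\le a_1\le2a_2/R$ whenever $v-t\ge2/R$.

The remaining times have length at most $2/R$, and there we use $a_*\le a_1$. Inserting these bounds in (12) proves the lemma. ∎

**Proposition 7 (junta theorem).** *Let $f$ be decreasing and local, with values in $[0,1]$. Let $v\geq0$ and $s\in(0,1]$, and let $T\ge1/s$ be large. Put $p(t)=\mathbb Ef(\mathcal I^t)$ and $g(A)=\mathbb Ef(A\cup\mathcal I^s)$. There are sets $J_0\subset J$ with $|J|\le e^{1000T}$ such that*
$$\int_{w\cap J_0=\emptyset}\mathbb E(D_wg(\mathcal I^v))^2\,d\nu\le C(1+v)s^{-3}T^{-1/24}p(v+s)+2e^{-T}|p'(v+s)|,\tag{13}$$
$$\int_{w\cap J_0\ne\emptyset}|D_{w\setminus J}\,g(A)|\,d\nu\le e^{-T}\qquad\text{for every }A\subset V.\tag{14}$$

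*Proof.* Use the notation of Lemma 5 for $\Phi(A)=g(\mathcal I^v\cup A)\in L^2$. Thus $\rho(w)=\mathbb E(D_wg(\mathcal I^v))^2\le1$. By (7), $\mathcal E_k(g)\le k!\,s^{-k}p(v+s)$. By (8), $I(w)=\mathbb E|D_wg(\mathcal I^v)|$ satisfies $\nu(I)=|p'(v+s)|$. Define
$$J_0=\{x:\bar\rho(x)\ge e^{-5T}\},\qquad J=J_0[e^{-300T}].$$

For finite $A\subset J_0$, Cauchy–Schwarz gives
$$e^{-5T}|A|\le\int\rho(w)\,|w\cap A|\,d\nu\le Cs^{-1/2}|A|^{5/6}.$$
So $|J_0|\le e^{31T}$, and (3) gives the bound on $|J|$.

To prove (13), apply Lemma 6 to $\psi=D_wg$. One of the two terms on its right side is at least $\rho(w)/2$. If it is the second, and if $\rho(w)\le e^{-4T}$, then $\rho(w)\le e^{-2T}\sqrt{\rho(w)}\le2e^{-T}I(w)$. Hence
$$\nu(\rho;\,\rho\le e^{-4T})\le C(1+v)T^{-1/24}\big(\mathcal E_2(g)+\mathcal E_3(g)\big)+2e^{-T}\nu(I).$$
A trajectory that avoids $J_0$ and has $\rho(w)>e^{-4T}$ satisfies $\rho(w)>e^T\sup_{x\in w}\bar\rho(x)$. By Lemma 5, such trajectories contribute at most $CT^{-1/12}(\mathcal E_1(g)+\mathcal E_2(g))$. This proves (13).

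For (14), note that the restriction of $\nu$ to trajectories hitting $J_0$ is at most $\Delta\sum_{x\in J_0}P_x\otimes P_x$, as a measure on ranges. Let $Y$ be a walk from $x\in J_0$, and let $\pi$ be the law of its first position outside $J$. For $y\notin J$,
$$\pi(y)\le P_x(\text{hit }y)\le CP_y(\text{hit }x)\le Ce^{-300T}.$$
By (4), $Y\setminus J$ can be coupled to lie inside a trajectory with law $\langle\pi,\ell(w)\rangle\,\nu(dw)$. Monotonicity, Cauchy–Schwarz, (5), (7) and (2) now give, for every set $B$,
$$E_x|D_{Y\setminus J}\,g(B)|\le(2\|G\pi\|_\infty/s)^{1/2}\le Cs^{-1/2}e^{-50T}.$$
Apply this to the two independent halves of the trajectory in turn, and sum over $x\in J_0$. ∎

## 5. Cutting the trajectories near a finite set

Write $\mu\preceq\mu'$ *with error* $\alpha$ if
$$\mathbb EF(\mathcal I(\mu'))\le\mathbb EF(\mathcal I(\mu))+\alpha$$
for every decreasing local $F$ with values in $[0,1]$. The error is uniform in $F$, whatever finite set $F$ depends on.

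**Proposition 8.** *Let $H$ be large and $|J|\le e^H$. There is a measure $\mu=\mu^{\rm in}+\mu^{\rm out}$ with the following properties. The measure $\mu^{\rm in}$ is carried by sets of at most $H^{102}$ vertices, and $\mu^{\rm out}$ by sets disjoint from $J$. For all $v\in[1/H,H]$,*
$$(1-1/H)\,v\nu\ \preceq\ v\mu\ \preceq\ (1+1/H)\,v\nu,$$
*each with error $e^{-H}$.*

The proof rests on the fact that one extra point with a spread-out law is almost invisible in a Poisson process. Collin [Co] uses this in total variation. We need a version with relative error.

**Lemma 9 (insertion).** *Let $I$ be an influence function under an intensity that is at least $v\mu'$. Let $q\ge0$ satisfy $\mu'(q)\le1$ and $\mu'(q^k)\le k!\,\beta^{k-1}$ for $k\ge2$. Then for every set $A$ and every $\epsilon\in(0,1)$,*
$$\Big|\int q(w)\big[I(A\cup w)-I(w)-I(A)\big]\,\mu'(dw)\Big|\le\epsilon I(A)+2e^{-\epsilon^2v/(8\beta)}.$$

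*Proof.* Let $\Psi=-D_AF\in[0,1]$. Then $I(A)=\mathbb E\Psi(\mathcal I)$ and $I(A\cup w)-I(w)=\mathbb E\Psi(\mathcal I\cup w)$. Let $Z=v^{-1}\sum q(w)$, where the sum runs over a Poisson subprocess of intensity $v\mu'$. By the Mecke formula, the left side equals
$$\big|\mathbb E[\Psi(\mathcal I)(Z-\mathbb EZ)]\big|\le\epsilon I(A)+\mathbb E(|Z-\mathbb EZ|-\epsilon)_+.$$
For $\lambda=\epsilon v/(4\beta)$, the moment bounds give
$$\log\mathbb Ee^{\pm\lambda(Z-\mathbb EZ)}\le2\lambda^2\beta/v=\lambda\epsilon/2.$$
So the last term is at most $2\lambda^{-1}e^{-\lambda\epsilon/2}$, which suffices if $\lambda\ge1$. If $\lambda<1$, the claim is trivial because its left side is at most $1$. ∎

**Proof of Proposition 8.** Let $J^+$ consist of $J$ and its neighbours, and let $U=J^+[e^{-20H}]$. By (3), $|U|\le Ce^{63H}$.

Cut each trajectory at rate $\kappa$ while it is in $U$, and let $\mu_\kappa$ be the intensity measure of the resulting pieces. Thus $\mu_0=\nu$, while in $\mathcal I(v\mu_\kappa)$ the pieces are independent. Let $P_x^\kappa$ be the law of the walk killed at rate $\kappa$ in $U$.

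Identities (4) and (5) hold with $\mu_\kappa$ and $P^\kappa_x$ in place of $\nu$ and $P_x$. The pieces that have a starting point have intensity $\kappa\sum_{x\in U}P_x^\kappa$.

**Step 1: changing the cutting rate.** Let $\kappa$ be small and $\epsilon=\kappa^{1/50}$. Let $I$ be an influence function under $v\mu_\kappa$, where $v\ge\epsilon$. We claim that
$$|\kappa\,(\partial_\kappa\mu_\kappa)(I)|\le C_1\epsilon\,\mu_\kappa(I)+C\eta,\qquad\text{where }\eta=\kappa|U|^2e^{-1/\epsilon}.\tag{15}$$

Let $Q_x=P_x^{\kappa(1+1/\epsilon)}$. Define a finite measure $\mathbf M$ by choosing a root $x\in U$ with weight $\kappa$ and then sampling independent walks $w_1,w_2\sim P_x^\kappa$ and $z_1,z_2\sim Q_x$. Put
$$S_1=\mathbf M[I(w_1)],\qquad S_2=\mathbf M[I(w_1\cup w_2)].$$
Then $S_1\le\mu_\kappa(I)$. An additional cut replaces one piece by two, so $\kappa(\partial_\kappa\mu_\kappa)(I)=2S_1-S_2$.

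Let $a(w)$ be $\kappa$ times the time that $w$ spends in $U$. The density of $Q_x$ with respect to $P^\kappa_x$ is
$$e^{-a(w)/\epsilon}\,(1+\epsilon^{-1}\mathbf 1_{\{w\text{ is killed}\}}).$$
Let $W_i$ be the unrooted piece with reversed past $z_i$ and future $w_i$. By (4), its distribution under $\mathbf M$ has $\mu_\kappa$-density
$$(1+\epsilon^{-1}\mathbf 1_{\{W\text{ has a start}\}})\int_0^{a(W)}e^{-y/\epsilon}dy\ \le\ \epsilon+\mathbf 1_{\{W\text{ has a start}\}}.\tag{16}$$
Here $y$ is the value of $a$ on the part of $W$ before the root. In particular $\mathbf M[I(W_i)]\le S_1+\epsilon\mu_\kappa(I)$.

*Upper bound on $S_2$.* Call $W_1$ good if $a(W_1)\ge\epsilon$ and $\max_{x\in U}\ell_x(W_1)\le\kappa^{-1/2}$. By (4), the event $a(w_1)\le\epsilon$ contributes at most $\epsilon\mu_\kappa(I)$ to $S_2$. Local times have uniform exponential tails, so the second condition fails with mass at most $C\eta$. Hence
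$$S_2\le\mathbf M[I(W_1\cup W_2);\,W_1\text{ good}]+\epsilon\mu_\kappa(I)+C\eta.$$

Given a good $W_1$, the variable $y$ in (16) has density at most $2/\epsilon$. So the conditional law $\pi$ of the root vertex satisfies $\|\pi\|_\infty\le2\kappa^{1/2}/\epsilon=2\epsilon^{24}$. The conditional law of $W_2$ has $\mu_\kappa$-density at most $(2/\epsilon)\langle\pi,\ell\rangle$. By (2) and (5), Lemma 9 applies with $A=W_1$ and $\beta=C\epsilon^6$. It gives
$$S_2\le2S_1+C\epsilon\mu_\kappa(I)+C\eta.$$

*Lower bound on $S_2$.* Along $w_2$, run an extra clock of rate $\kappa/\epsilon$ in $U$. If its first ring occurs after time $\kappa^{-1/2}$, keep only the part of $w_2$ after that ring. Otherwise, or if there is no ring, discard the sample.

Given the root $x$, the kept part has the subprobability law $\sum_{y\in U}k(x,y)P_y^\kappa$, where
$$k(x,y)=\frac\kappa\epsilon\int_{\kappa^{-1/2}}^\infty Q_x(\text{the walk is at }y\text{ at time }t)\,dt=k(y,x).$$
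By (H), its $\mu_\kappa$-density is at most $C\epsilon^{-1}\kappa^{1/4}\le C\epsilon^6$. Its mass $k(x)=\sum_{y\in U}k(x,y)$ is at least $1-2\epsilon-Q_x(\text{never killed})$.

Lemma 9 with $A=w_1$, together with the symmetry of $k$, gives
$$S_2\ge2\kappa\sum_{x\in U}k(x)\,P_x^\kappa(I)-\epsilon S_1-C\eta.$$
By (16), $\mathbf M[I(w_1);\,z_1\text{ is never killed}]\le\epsilon\mu_\kappa(I)$. Therefore $S_2\ge2S_1-C\epsilon\mu_\kappa(I)-C\eta$. This proves (15).

Now fix $\kappa=H^{-100}$, so that $\epsilon=H^{-2}$. Apply (8) and (15) along the two curves
$$t\mapsto v\exp(\pm50C_1t^{1/50})\,\mu_t,\qquad 0<t\le\kappa .$$
For $v\in[1/(2H),2H]$ this yields
$$e^{-50C_1\epsilon}\,v\mu_\kappa\preceq v\nu\preceq e^{50C_1\epsilon}\,v\mu_\kappa,\tag{17}$$
with errors at most $CH|U|^2e^{-H^2}\le e^{-2H}$.

**Step 2: shortening the pieces that meet $J$.** These pieces can still be long, because they may leave $U$ before being cut. Let $\mu^{\rm out}$ be the restriction of $\mu_\kappa$ to pieces that avoid $J$, and put $L=20H/\kappa$.

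A walk that visits $J^+$ after time $L$ has either survived in $U$ until time $L$ or reached $J^+$ from outside $U$. So for every $z$,
$$P_z^\kappa(\text{visit }J^+\text{ at some time}\ge L)\le2e^{-20H}.\tag{18}$$

A piece that meets $J$ either starts in $J$ or first enters it by a jump. These pieces are therefore the sets $w_1\cup w_2$ under the measure
$$\sum_{x\in J}\Big(\kappa\,\delta_\emptyset+\sum_{y\sim x}P_y^\kappa\Big)(dw_1)\,P_x^\kappa(dw_2),$$
restricted to $w_1\cap J=\emptyset$. Let $\Pi$ be the same measure restricted only to $w_1[0,L]\cap J=\emptyset$. Its mass is at most $Ce^H$. Let $\lambda_0,\lambda_1,\lambda_2$ be the respective distributions under $\Pi$ of
$$w_1\cup w_2,\qquad w_1\cup w_2[0,2L],\qquad w_1[0,2L]\cup w_2[0,2L].$$
By (18), the measures $\mu_\kappa$ and $\mu^{\rm out}+\lambda_0$ differ by mass at most $Ce^{-19H}$.

Let $I$ be an influence function under an intensity that is at least $\epsilon\mu^{\rm out}$. We claim that
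$$\lambda_i(I)\le(1+\epsilon)\lambda_{i+1}(I)+\epsilon\mu^{\rm out}(I)+e^{-4H}\qquad(i=0,1).\tag{19}$$

Take $i=0$, and put $A=w_1\cup w_2[0,2L]$. Choose $t$ uniformly in $[L,2L]$. If $w_2$ is alive at time $t$, let $W$ be the union of two fresh killed walks from $w_2(t)$. Otherwise let $W=\emptyset$. The Markov property at time $t$ and monotonicity give $\lambda_0(I)\le\int\mathbb EI(A\cup W)\,d\Pi$.

Given $(w_1,w_2)$, the law of $W$ on $\{W\ne\emptyset\}$ has $\mu_\kappa$-density $\langle\pi,\ell\rangle$, where
$$\pi(z)=\frac1L\int_L^{2L}\mathbf 1\{w_2(t)=z\}\,dt.$$

We discard two events. By (18), $W$ meets $J$ with total mass at most $Ce^{-19H}$. The event $\|\pi\|_\infty>L^{-1/2}$ has mass at most $Ce^HLe^{-c\sqrt L}$. Indeed, the walk visits on average at most $1+\Delta L$ vertices during $[L,2L]$, and the local time at each has an exponential tail.

Otherwise Lemma 9 applies with $\mu'=\mu^{\rm out}$ and $\beta=CL^{-1/6}$. With $\varrho=\int\pi\,d\Pi$, it gives
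$$\lambda_0(I)\le(1+\epsilon)\lambda_1(I)+\mu^{\rm out}(\langle\varrho,\ell\rangle I)+Ce^{-19H}.$$
We have $\|\varrho\|_1\le Ce^H$. By reversibility and (18), $\|\varrho\|_\infty\le Ce^{-20H}$. So (2) and (5) give
$$\mu^{\rm out}(\langle\varrho,\ell\rangle I)\le\epsilon\mu^{\rm out}(I)+\epsilon^{-1}\mu_\kappa(\langle\varrho,\ell\rangle^2)\le\epsilon\mu^{\rm out}(I)+CH^2e^{-5H}.$$
This proves (19) for $i=0$. For $i=1$, use $w_1$ in place of $w_2$. The Markov property still applies, because the restriction in $\Pi$ concerns only times up to $L$.

Since $\lambda_2(I)\le\lambda_0(I)$, inequality (19) shows that the curve
$$\tilde\mu_t=ve^{3\epsilon t}\big(\mu^{\rm out}+(1-t)\lambda_0+t\lambda_2\big),\qquad0\le t\le1,$$
satisfies $(\partial_t\tilde\mu_t)(I)\ge-Cve^{-4H}$. Hence, for $v\in[1/(2H),2H]$,
$$v(\mu^{\rm out}+\lambda_2)\preceq v(\mu^{\rm out}+\lambda_0)\preceq ve^{3\epsilon}(\mu^{\rm out}+\lambda_2).\tag{20}$$
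The first comparison has error $0$. By (8), the second has error at most $e^{-2H}$.

Finally, let $\mu^{\rm in}$ be the restriction of $\lambda_2$ to sets with at most $H^{102}$ vertices. The number of jumps in time $4L$ is dominated by a Poisson variable of mean $80\Delta H^{101}$. So the removed mass is at most $e^{-3H}$. Combining (17) and (20) proves the proposition. ∎

## 6. Proof of Theorem 3

We use the two-function OSSS inequality [OSSS]. Let $\xi$ be a finite family of independent bits, and let $\xi^{(i)}$ be $\xi$ with bit $i$ resampled. Suppose that $\chi(\xi)\in\{0,1\}$ is computed by a decision tree that queries bit $i$ with probability $\delta_i$. Then for every real function $\Psi$,
$$\operatorname{Cov}(\chi,\Psi)\le\sum_i\delta_i\,\mathbb E|\Psi(\xi)-\Psi(\xi^{(i)})|.\tag{21}$$

Let $K$ be large, $u\le K$, $\theta_m(u)\le K^{-b}$ and $n=mK^b$. Fix a vertex $o$. Let $f(A)$ be the indicator that the cluster of $o$ in $V\setminus A$ has at least $n$ vertices. This function is decreasing and depends only on the ball $\Lambda$ of radius $n$ around $o$. Put $p(t)=\mathbb Ef(\mathcal I^t)$.

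Suppose, for a contradiction, that $p(u+1/K)>e^{-K}$.

**Step 1: a level at which $p$ varies slowly.** The function $-\log p$ increases by at most $K$ on $[u,u+1/K]$. By the Hardy–Littlewood maximal inequality, there is a point $t_0$ in the middle third of this interval such that
$$|\log p(t)-\log p(t_0)|\le CK^2|t-t_0|$$
throughout the interval. Write $\theta=p(t_0)\ge e^{-K}$. Then
$$|p(t)-\theta|\le CK^2|t-t_0|\,\theta\qquad\text{for }|t-t_0|\le K^{-2}.\tag{22}$$

Set
$$s=K^{-3},\quad r=K^{-7},\quad T=K^{300},\quad H=1000T,\quad v=t_0-s>u.$$
Let $g(A)=\mathbb Ef(A\cup\mathcal I^s)$, so that $0\le g\le f$. Proposition 7 gives sets $J_0\subset J$ with $|J|\le e^H$ that satisfy (14) and
$$\int_{w\cap J_0=\emptyset}\mathbb E(D_wg(\mathcal I^v))^2\,d\nu\le CK^{-2}\theta.\tag{23}$$

**Step 2: randomness outside $J$ has little effect.** Put $\Gamma(A,B)=g(A\cup(B\setminus J))$. For $\sigma\in[0,r]$, let $A_\sigma=\mathcal I^{v+\sigma}$, and let $B_\sigma$ be an independent interlacement at level $r+\sigma$. Couple each family monotonically in $\sigma$. Write
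$$X_\sigma=A_\sigma\cup(B_\sigma\setminus J),\qquad\Gamma_\sigma=g(X_\sigma).$$
The set $X_\sigma$ contains $\mathcal I^v$ and is contained in an interlacement at level $v+3r$. By (22),
$$(1-CK^2r)\,\theta\le\mathbb E\Gamma_\sigma\le\theta.\tag{24}$$

For $A\subset A'$, apply (7) to the function $f(A\cup\cdot)-f(A'\cup\cdot)$, which takes values in $[0,1]$. This gives
$$\int(D_wg(A)-D_wg(A'))^2\,d\nu\le s^{-1}\big(g(A)-g(A')\big).$$
Since $K^2r/s=K^{-2}$, the bound (23) also holds with $X_\sigma$ in place of $\mathcal I^v$.

Now apply the Poincaré inequality to $B_\sigma$. When $w$ avoids $J_0$, use $|D_{w\setminus J}g|\le|D_wg|$. Otherwise use (14), noting that $e^{-T}\le K^{-2}\theta$. We obtain
$$\mathbb E\operatorname{Var}(\Gamma_\sigma\mid A_\sigma)\le2r\int\mathbb E(D_{w\setminus J}\,g(X_\sigma))^2d\nu\le CrK^{-2}\theta.\tag{25}$$

By (24) and the pigeonhole principle, there is an interval $[\sigma_-,\sigma_+]\subset[0,r]$ of length $K^{-11}$ with
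$$\mathbb E\Gamma_{\sigma_-}-\mathbb E\Gamma_{\sigma_+}\le CrK^{-2}\theta.\tag{26}$$

**Step 3: passing to independent pieces.** Let $\mu$ be given by Proposition 8. For $\sigma$ in the middle third of $[\sigma_-,\sigma_+]$, take independent sets
$$\hat A=\mathcal I((v+\sigma)\mu),\qquad\hat B=\mathcal I((r+\sigma)\mu).$$
Put $\hat X=\hat A\cup(\hat B\setminus J)$ and $\hat\Gamma=g(\hat X)$.

We have $2K/H\le K^{-11}/3$. So, in the sense of $\preceq$ with error $e^{-H}$, the set $\hat A$ lies between $A_{\sigma_-}$ and $A_{\sigma_+}$, and $\hat B$ lies between $B_{\sigma_-}$ and $B_{\sigma_+}$. Apply these comparisons in one argument at a time. With (22) and (24) we get
$$\theta/2\le\mathbb E\hat\Gamma\le\mathbb Ef(\hat X)\le2\theta.\tag{27}$$
Squares of nonnegative decreasing functions are decreasing, so we also get
$$\mathbb E\hat\Gamma^2\le\mathbb E\Gamma_{\sigma_-}^2+2e^{-H},\qquad\mathbb E\big[\mathbb E(\hat\Gamma\mid\hat A)^2\big]\ge\mathbb E\big[\mathbb E(\Gamma_{\sigma_+}\mid A_{\sigma_+})^2\big]-3e^{-H}.$$
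Moreover $\Gamma_{\sigma_-}^2-\Gamma_{\sigma_+}^2\le2(\Gamma_{\sigma_-}-\Gamma_{\sigma_+})$. Together with (25) and (26), this gives
$$\mathbb E\operatorname{Var}(\hat\Gamma\mid\hat A)\le CrK^{-2}\theta.\tag{28}$$

Let $\mathcal F$ be generated by the sets coming from $\mu^{\rm in}$ in both Poisson processes. Put $\bar\Gamma=\mathbb E[\hat\Gamma\mid\mathcal F]$.

The sets coming from $\mu^{\rm out}$ avoid $J$, so they play the same role in $\hat A$ and in $\hat B$. Given $\mathcal F$, the variable $\hat\Gamma$ is therefore a function of their superposition $\zeta_A+\zeta_B$. The process $\zeta_B$ carries a fraction $\alpha\ge r/(2K)$ of the total intensity. By (6), conditioning on $\zeta_A$ multiplies the $k$-th chaos weight $z_k$ by $(1-\alpha)^k$. Hence
$$\alpha\,\mathbb E(\hat\Gamma-\bar\Gamma)^2\le\mathbb E\operatorname{Var}(\hat\Gamma\mid\mathcal F,\zeta_A)\le\mathbb E\operatorname{Var}(\hat\Gamma\mid\hat A).$$
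By (28),
$$\mathbb E(\hat\Gamma-\bar\Gamma)^2\le C\theta/K.\tag{29}$$

These bounds hold for every $\sigma$ in the middle third. By (27) and the mean value theorem, we can fix such a $\sigma$ with
$$|\partial_\sigma\mathbb E\hat\Gamma|\le6K^{11}\theta.\tag{30}$$

**Step 4: the OSSS inequality.** Colour each vertex of $\Lambda$ green independently with probability $1/n$. Let $\chi_x$ be the indicator that $x$ is joined to a green vertex by a path in $\Lambda\setminus\hat X$. After averaging over the colours, this is a decreasing local function of $\hat X$. Since $\hat X\supset\hat A$, Proposition 8 and the hypothesis give
$$\mathbb E\chi_x\le\theta_m(u)+m/n+e^{-H}\le3K^{-b}.\tag{31}$$

*Lower bound on the covariance.* If $\hat\Gamma>0$, then $f(\hat X)=1$. Given such a configuration, $\chi_o=1$ with probability at least $1-e^{-1}$. Also, $(\hat\Gamma-\bar\Gamma)_+$ vanishes unless $f(\hat X)=1$. By Cauchy–Schwarz, (27), (29) and (31),
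$$\operatorname{Cov}(\chi_o,\bar\Gamma)\ge(1-e^{-1}-3K^{-b})\,\mathbb E\hat\Gamma-\sqrt{2\theta\cdot C\theta/K}\ \ge\ \theta/4.\tag{32}$$

*Upper bound on the covariance.* Take one bit for each of the two Poisson processes, each type (in or out), and each nonempty $S\subset\Lambda$. It records whether that process contains a set of that type with trace $S$ on $\Lambda$. These bits and the colours are independent, and $\bar\Gamma$ depends only on the in-bits.

Compute $\chi_o$ by reading all the colours and then exploring the clusters of all green vertices in $\Lambda\setminus\hat X$. To examine a vertex, query every bit whose set $S$ contains it. An examined vertex is green or has a neighbour $x$ with $\chi_x=1$. An in-bit that is not identically zero has $|S|\le H^{102}$. By (31), it is queried with probability at most $CH^{102}K^{-b}$.

By Jensen's inequality, the influence of a bit on $\bar\Gamma$ in (21) is at most its influence on $\hat\Gamma$. A bit of Poisson mass $\lambda$ equals $1$ with probability $1-e^{-\lambda}$. So its influence on $\hat\Gamma$ is at most $2\lambda$ times the expected decrease of $\hat\Gamma$ when the bit is set to $1$. By (8) and (30), the sum of the influences is at most
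$$4K\,|\partial_\sigma\mathbb E\hat\Gamma|\le24K^{12}\theta.$$
Thus (21) gives
$$\operatorname{Cov}(\chi_o,\bar\Gamma)\le CH^{102}K^{12-b}\theta\le CK^{30612-b}\theta.$$

As $b=31000$, this contradicts (32) for large $K$. Hence $p(u+1/K)\le e^{-K}$. The vertex $o$ was arbitrary, so Theorem 3 follows. ∎
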